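# The Szegő–Weinberger inequality on the sphere up to half the volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$, geodesic balls uniquely maximize the first positive Neumann eigenvalue among all domains in $\mathbb S^n$ of given volume $m\le|\mathbb S^n|/2$. No assumption on position or topology is needed, and the inequality is stable. We also show that $1/2$ is the largest volume fraction for which this holds in all dimensions.

## 1. Introduction

For a Lipschitz open set $\Omega\subset\mathbb S^n$, let
$$\mu_1(\Omega)=\min\Big\{\int_\Omega|\nabla f|^2:\ \int_\Omega f=0,\ \int_\Omega f^2=1\Big\}.$$
Let $D$ be a cap (geodesic ball) with $|D|=|\Omega|$. The spherical analogue of the Szegő–Weinberger inequality is
$$\mu_1(\Omega)\le\mu_1(D).\tag{1}$$

### Previous results

- Ashbaugh and Benguria [AB] proved (1) in 1995 for $\Omega$ contained in a hemisphere. You and Zhang [YZ] recently proved a harmonic-mean version in that setting.
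- Bucur, Martinet and Nahon [BMN] proved (1) when $\Omega$ is disjoint from a cap of the same volume, or from an isometric copy of itself.
- For simply connected $\Omega\subset\mathbb S^2$, (1) was proved by Bandle [B] up to half the area, by Langford and Laugesen [LL] up to 94%, and by Provenzano and Savo [PS] for all areas.
- Inequality (1) can fail for large volumes. Bucur, Laugesen, Martinet and Nahon [BLMN] showed this on $\mathbb S^2$ for cap radii $R>\Theta-\delta$, where $0.70\pi<\Theta<0.71\pi$ and $\delta>0$ is unspecified. Hu, Liu, Wu and Zou [HLWZ] gave a counterexample of volume greater than $|\mathbb S^n|/2$ for each $n\ge3$.

Whether (1) holds under the sole condition $|\Omega|\le|\mathbb S^n|/2$ is asked in [BMN] and [LL]. For $n=2$ it is the first open problem of [BLMN], and [HLWZ] records it as still open. Numerical evidence in [BMN] indicates that the corresponding statement for densities is false, which would rule out a proof by Weinberger's mass transplantation.

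### New results

**Theorem A.** *Let $n\ge2$, and let $\Omega\subset\mathbb S^n$ be a Lipschitz open set of volume $0<m\le|\mathbb S^n|/2$. Then (1) holds, with equality only if $\Omega$ is a cap. More precisely, there is $C=C(n,m)>0$ such that*
$$\mu_1(D)-\mu_1(\Omega)\ge C\min_{D'}|\Omega\triangle D'|^{p},$$
*where $D'$ ranges over caps of volume $m$. Here $p=2$ if $m<|\mathbb S^n|/2$, and $p=3$ if $m=|\mathbb S^n|/2$.*

**Theorem B.** *Let $n\ge2$, and let $D$ be a cap of radius $R<\pi$ with $\cos R\le-1/n$. Then there is a smooth domain $\Omega$ with $|\Omega|=|D|$ and $\mu_1(\Omega)>\mu_1(D)$.*

The cap with $\cos R=-1/n$ has volume fraction $3/4$ when $n=2$. In general its volume fraction is at most
$$\frac12+\frac{|\mathbb S^{n-1}|}{n|\mathbb S^n|}\le\frac12+\frac1{\sqrt{2\pi n}}.$$
So $1/2$ is the best dimension-free constant in Theorem A. We do not determine the exact threshold in a fixed dimension.

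### Method

Felli, Liverani and Ognibene [FLO] correct a Neumann eigenfunction by a torsion function when a small hole is removed. The correction lowers the Rayleigh quotient by a torsional rigidity of the hole. This gain is absent from Weinberger's argument.

Torsional rigidity is a supremum over correctors, so an explicit corrector bounds it from below even when the hole is not small. We build one from the Green potential of a combination of $1_\Omega$ and $1_D$, in the spirit of the trial fields of Hashin and Shtrikman [HS]. The resulting nonlocal error is controlled by the spherical Riesz rearrangement inequality.

## 2. The eigenfunctions of a cap

Fix a pole $e$ and write $x=y\omega+ze\in\mathbb S^n$, where $y=\sin r$, $z=\cos r$, and $\omega$ is a unit vector in $e^\perp$. Recall that $\nabla^2z=-z\,\mathrm{Id}$. Unlabelled integrals and $L^2$ norms $\|\cdot\|$ are over $\mathbb S^n$, and $\bar f$ is the mean over $\mathbb S^n$. For $D=\{r<R\}$ put
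$$a=\cos R,\quad m=|D|,\quad\theta=\frac m{|\mathbb S^n|},\quad P=\int_Dz,\quad\mu=\mu_1(D),\quad\kappa=\mu-n.$$
For scalar or $\mathbb R^{n+1}$-valued functions, differentiated componentwise, let
$$q(F_1,F_2)=\nabla F_1\cdot\nabla F_2-\mu F_1\cdot F_2 .$$

We use the following known facts ([AB]; see also [LL, Prop. 4.1], [HLWZ, Lemma 4.4] and [YZ, Lemma 4.1]). For $0<R<\pi$, the eigenspace of $\mu$ is spanned by the components of $u=g(r)\omega$. Here $g(0)=g'(R)=0$, $g>0$ on $(0,R]$, and
$$g''+(n-1)\frac zy\,g'+\Big(\mu-\frac{n-1}{y^2}\Big)g=0.\tag{2}$$
If $R\le\pi/2$, then $g'\ge0$.

We normalize $g(R)=\sin R$. The Neumann condition gives
$$\int_Dq(u,F)=0\qquad\text{for all }F\in H^1(D;\mathbb R^{n+1}).\tag{3}$$
Put $w=zg/y-g'=-y\,(g/y)'$. Since $y$ solves (2) with $n$ in place of $\mu$, the Wronskian identity gives
$$y^nw=\kappa\int_0^ry^ng\,dr,\qquad w(R)=a.\tag{4}$$
In particular, $\kappa$ has the sign of $a$.

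From here through Section 4 we assume $R\le\pi/2$. Thus $a\ge0$, $\kappa\ge0$ and $\theta\le1/2$. Define
$$X=x-ae,\qquad Z=(u-X)1_D=\big((g-y)\omega-(z-a)e\big)1_D.$$
The map $Z$ is Lipschitz on $\mathbb S^n$, because $u=X$ on $\partial D$.

**Lemma 1.** *We have $\mu a^2\le\kappa$ and $\mu aP\le2\kappa m$. Moreover,*
$$2\big(1+q(X,Z)\big)\ge(2\mu+\kappa+2)|Z|^2\qquad\text{in }D.\tag{5}$$

*Proof.* Since $P=|\mathbb S^{n-1}|\sin^nR/n$, evaluating (4) at $R$ gives
$$naP=\kappa\int_Dyg\le\kappa m(1-a^2).$$
As $P\ge am$, this implies $\mu a^2\le\kappa$. It also gives $\mu aP=naP+\kappa aP\le2\kappa m$.

By (4), $w\ge0$. So $g/y$ is nonincreasing and $g\ge y$. For $t\le r$, monotonicity of $y,z,g$ gives
$$nz(r)\,y(t)^ng(t)\le y(r)g(r)\,(y^n)'(t).$$
Integrating in $t$ and using (4), we get $nzw/y\le\kappa g$. Hence $w'=\kappa g-nzw/y\ge0$, and so $w\le a$. Equivalently,
$$yg'\ge gz-ay.$$

The radial function
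$$L:=1+q(X,Z)=1-n+zg'+(n-1)\frac gy-\mu\big(y(g-y)-(z-a)^2\big)$$
vanishes at $r=R$, as does $|Z|^2$. Differentiating with the help of (2),
$$-L'=2\mu(gz-ay)+(\kappa+2)yg'\ge(2\mu+\kappa+2)(gz-ay),$$
$$-\tfrac12\big(|Z|^2\big)'=gz-ay-(g-y)g'\le gz-ay.$$
Integration from $r$ to $R$ proves (5). ∎

**Lemma 2.** *Let $\sigma=\min\{1/\sqrt2,\ 2/\sqrt n\}$. Every $\phi\in H^1(\mathbb S^n)$ of mean zero satisfies*
$$n\Big|\int z\phi^2\Big|\le\sigma\|\nabla\phi\|^2.$$
*The number $c=\frac n{n+1}(\mu+\kappa-\sigma\mu a)$ is positive, and $\mu^2/c<\mu+\kappa+2$.*

*Proof.* We have $n\int z\phi^2=2\int\phi\,\nabla z\cdot\nabla\phi$ and $n\|\phi\|^2\le\|\nabla\phi\|^2$. This gives the constant $2/\sqrt n$.

For the other constant, split $\phi=\phi_++\phi_-$ into its antipodally even and odd parts. The lowest positive even eigenvalue of $\mathbb S^n$ is $2(n+1)$, so
$$n\Big|\int z\phi^2\Big|=2n\Big|\int z\phi_+\phi_-\Big|\le\frac{2n\|\nabla\phi_+\|\|\nabla\phi_-\|}{\sqrt{2n(n+1)}}\le\frac{\|\nabla\phi\|^2}{\sqrt2}.$$

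Now put $t=\sqrt{\kappa/\mu}$. Then $1/\mu=(1-t^2)/n$, and $a\le t$ by Lemma 1. Since $1+t^2-\sigma t\ge1-\sigma^2/4>0$, we have $c>0$ and
$$\begin{aligned}(n+1)\Big(\frac{c(\mu+\kappa+2)}{\mu^2}-1\Big)&\ge(1+t^2-\sigma t)\big(n+2+(n-2)t^2\big)-(n+1)\\&\ge1-(n+2)\sigma t+\Big(2n-\frac{(n-2)\sigma^2}4\Big)t^2.\end{aligned}$$
The last quadratic has negative discriminant exactly when $\sigma^2(n^2+5n+2)<8n$. This holds for $2\le n\le8$ with $\sigma^2=1/2$, and for $n\ge8$ with $\sigma^2=4/n$. ∎

## 3. Green potentials and rearrangement

Let $Gf$ be the mean-zero solution of $-\Delta Gf=f-\bar f$. Define a symmetric bilinear form on $L^2(\mathbb S^n)$ by
$$\mathcal K(f,h)=n\int z\,\nabla Gf\cdot\nabla Gh+\bar f\int zh+\bar h\int zf,$$
and write $\mathcal K(f)=\mathcal K(f,f)$.

**Lemma 3.** *If $|\Omega|=|D|\le|\mathbb S^n|/2$, then $\mathcal K(1_\Omega)\le\mathcal K(1_D)$.*

*Proof.* Expand $f=\sum f_l$ in spherical harmonics, with eigenvalues $\lambda_l=l(l+n-1)$. Multiplication by $z$ couples only adjacent degrees, and
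$$\int z\,\nabla f_l\cdot\nabla f_j=\tfrac12(\lambda_l+\lambda_j-n)\int zf_lf_j.$$
Since $\lambda_l+\lambda_{l+1}-n=2l(l+n)$, we obtain
$$\tfrac12\mathcal K(f)=\int zf_0f_1+\sum_{l\ge1}\frac n{(l+1)(l+n-1)}\int zf_lf_{l+1}.\tag{6}$$

Let $b(\rho)=n\int_\rho^1t^{n-3}\,dt$, so that $\int_0^1\rho^lb\,d\rho=\frac n{(l+1)(l+n-1)}$. Define
$$K(t)=\frac1{|\mathbb S^n|}\left(\int_0^1\frac{(1-\rho)\,b(\rho)\,d\rho}{(1-2\rho t+\rho^2)^{(n+1)/2}}-\frac1{n-1}\right).$$
The Poisson kernel $|\mathbb S^n|^{-1}(1-\rho^2)(1-2\rho\,x\cdot x'+\rho^2)^{-(n+1)/2}$ acts on degree $l$ by $\rho^l$. Hence the integrable kernel $K(x\cdot x')$ acts on degree $l$ by
$$k_l=\int_0^1\frac{\rho^l\,b(\rho)}{1+\rho}\,d\rho-\frac{1_{\{l=0\}}}{n-1}.$$
The sums $k_l+k_{l+1}$ are exactly the coefficients in (6), including $k_0+k_1=1$. Therefore
$$\mathcal K(f)=2\iint z(x)f(x)\,K(x\cdot x')\,f(x')\,dx\,dx'.$$

The function $K$ is increasing, and we claim that $K(-1)=0$. For real $n>2$ we have $b=n(1-\rho^{n-2})/(n-2)$. Substituting $\rho\mapsto1/\rho$ in the term containing $\rho^{n-2}$ gives
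$$\int_0^1\frac{(1-\rho)\,b(\rho)}{(1+\rho)^{n+1}}\,d\rho=\frac n{n-2}\int_0^\infty\frac{1-\rho}{(1+\rho)^{n+1}}\,d\rho=\frac1{n-1}.$$
The case $n=2$ follows by letting $n\downarrow2$. Thus $K\ge0$.

The Baernstein–Taylor inequality [BT] states that, for nondecreasing $K\ge0$ and $f,h\ge0$,
$$\iint f(x)K(x\cdot x')h(x')\le\iint f^*(x)K(x\cdot x')h^*(x'),$$
where $*$ denotes symmetric decreasing rearrangement about $e$. (Unbounded kernels are covered by truncation.) Take $f=z_+1_\Omega\ge z1_\Omega$ and $h=1_\Omega$. Then $h^*=1_D$. Also $f^*\le z_+$, and $f^*$ vanishes outside $D$. Since $z\ge0$ on $D$, we get $f^*\le z1_D$, and the lemma follows. ∎

**Lemma 4.** *Regard $\psi=G1_D$ and $\psi_1=G(z1_D)$ as functions of $z\in(-1,1)$. Then*
$$\psi'\ge0,\qquad nz\psi'<1-\theta,\qquad0\le\psi_1'\le1/n.$$
*Moreover, $\mathcal K(1_D)\le(1+\theta)P$.*

*Proof.* For $f=f(z)$,
$$(Gf)'(z)=(1-z^2)^{-n/2}\int_z^1\big(f(t)-\bar f\big)(1-t^2)^{n/2-1}\,dt.$$
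Thus $(Gf)'\ge0$ whenever $f-\bar f$ changes sign once, from negative to positive. This applies to $1_D$, $z1_D$ and $z(1-1_D)$. Since $Gz=z/n$, we get $\psi'\ge0$ and $0\le\psi_1'\le1/n$.

For $z\le0$ we have $nz\psi'\le0$. For $0<z<1$,
$$nz\psi'<(1-\theta)(1-z^2)^{-n/2}\int_z^1nt(1-t^2)^{n/2-1}\,dt=1-\theta.$$
Finally, $n\int z|\nabla\psi|^2\le(1-\theta)\int\nabla z\cdot\nabla\psi=(1-\theta)P$. Adding $2\theta P$ gives the bound on $\mathcal K(1_D)$. ∎

## 4. Proof of Theorem A

### Step 1. Centering

For a pole $e$ and $s\in[0,1]$, put $\tau=1-s$ and
$$Y=x-sae,\qquad H=Y+sZ.$$
Thus $H=\tau x+su$ in $D$, and $H=Y$ outside $D$.

At $s=0$ the map $H$ does not depend on $e$. Hence $se\mapsto\int_\Omega H$ is a continuous vector field on the closed unit ball of $\mathbb R^{n+1}$. At $s=1$ we have $e\cdot H=\min\{z-a,0\}\le0$. By Brouwer's theorem, we can therefore fix $s$ and $e$ such that
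$$\int_\Omega H=0.$$

Let $A=\Omega\setminus D$, $B=D\setminus\Omega$ and $\eta=1_A-1_B$. Note that $|A|=|B|$. Put
$$\alpha=\int_A(a-z)\ge0,\qquad\beta=\int_B(z-a)\ge0,\qquad\delta=\alpha+\beta=-\int\eta z.$$
We have $e\cdot H=\tau z$ in $D$, and $e\cdot H=z-a+\tau a$ outside $D$. So the centering condition gives $\tau P-\tau\beta-\alpha=0$, that is,
$$\delta=\tau P+s\beta.\tag{7}$$

### Step 2. The corrector

Define
$$\zeta=1_\Omega-s1_D=\eta+\tau1_D,\qquad\phi=G\zeta,\qquad V=\nabla\phi+\phi x.$$
Then $\phi\in H^2(\mathbb S^n)$ and $V\in H^1(\mathbb S^n;\mathbb R^{n+1})$. The normal parts of the derivatives of $\nabla\phi$ and $\phi x$ cancel, so $\nabla V=\nabla^2\phi+\phi\,\mathrm{Id}$. Using Bochner's formula, we find
$$q(x,V)=\Delta\phi-\kappa\phi,\qquad\|\nabla V\|^2=\|\Delta\phi\|^2-(n+1)\|\nabla\phi\|^2+n\|\phi\|^2.$$

The function $\zeta$ equals $1$ on $A$, $\tau$ on $D\setminus B$, $-s$ on $B$, and $0$ elsewhere. Its mean is $\tau\theta$. Hence
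$$\|\Delta\phi\|^2=\|\zeta-\bar\zeta\|^2=\tau^2(1-\theta)m+2s|B|.$$
This identity uses that $\Omega$ is a set and not a density. Since $n\|\phi\|^2\le\|\nabla\phi\|^2$ and $\theta\le1/2$,
$$\begin{aligned}T:=2\int\zeta\,q(x,V)+\|\nabla V\|^2&=-\|\Delta\phi\|^2-(2\kappa+n+1)\|\nabla\phi\|^2+n\|\phi\|^2\\&\le-\tfrac12\tau^2m-2s|B|-(\mu+\kappa)\|\nabla\phi\|^2.\end{aligned}\tag{8}$$

### Step 3. Expansion of the energy

Let $F=H+V-\frac1m\int_\Omega V$, which has mean zero on $\Omega$, and put $Q=\int_\Omega q(F,F)$. Then
$$\big(\mu_1(\Omega)-\mu\big)\int_\Omega|F|^2\le Q\le\int_\Omega\big(q(H,H)+2q(H,V)+|\nabla V|^2\big).\tag{9}$$
The second inequality uses $\int_\Omega H=0$.

Write $\int_\Omega=\int_D+\int_A-\int_B$. On $D$ use $H=\tau x+su$ and (3). On $A$ and $B$ use $H=Y+sZ$, together with
$$q(Y,Y)=\text{const}+2\mu saz,\qquad q(Y,Z)=q(X,Z)+\mu\tau a(z-a)\ \text{ in }D.$$
This gives
$$\int_\Omega q(H,H)=-\tau^2\kappa m-2\mu sa(\delta+\tau\beta)-\int_B\big(2s\,q(X,Z)+s^2q(Z,Z)\big),$$
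$$\int_\Omega q(H,V)=\int\zeta\,q(x,V)+\mu sa\int\eta\,e\cdot V-s\int_Bq(Z,V).$$
Also $\int_\Omega|\nabla V|^2\le\|\nabla V\|^2-\int_B|\nabla V|^2$. Insert these three relations in (9), and discard the term $-\int_B|s\nabla Z+\nabla V|^2$. With $J=2\int\eta\,e\cdot V$, we obtain
$$\begin{aligned}Q\le{}&T-\tau^2\kappa m+\mu sa\,(J-2\delta-2\tau\beta)\\&+\int_B\big(-2s\,q(X,Z)+s^2\mu|Z|^2+2s\mu\,Z\cdot V\big).\end{aligned}\tag{10}$$

### Step 4. The nonlocal term

We claim that there is $\gamma=\gamma(n,m)>0$ such that
$$J\le2\delta+2\tau\beta+\tfrac12\tau^2P+n\int z\phi^2-2s\gamma\alpha.\tag{11}$$

We have $e\cdot V=\nabla z\cdot\nabla\phi+z\phi$. Integration by parts gives
$$-2\int\Delta\phi\,\nabla z\cdot\nabla\phi=(n-2)\int z|\nabla\phi|^2,\qquad-2\int z\phi\,\Delta\phi=2\int z|\nabla\phi|^2+n\int z\phi^2,$$
and $\int e\cdot V=(1+\frac1n)\int z\zeta$. By (7), $\int z\zeta=\tau P-\delta\le0$. Therefore
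$$2\int\zeta\,e\cdot V=\mathcal K(\zeta)+n\int z\phi^2+\frac2n\,\bar\zeta\int z\zeta\le\mathcal K(\zeta)+n\int z\phi^2.\tag{12}$$

By Lemma 3 and $1_\Omega=1_D+\eta$,
$$\mathcal K(\zeta)=\mathcal K(1_\Omega)-2s\,\mathcal K(1_\Omega,1_D)+s^2\mathcal K(1_D)\le\tau^2\mathcal K(1_D)-2s\,\mathcal K(\eta,1_D).$$
Since $\bar\eta=0$, we have $\mathcal K(\eta,1_D)=\int\eta\,U(z)$, where $U'=nz\psi'+\theta$ and $U(a)=0$. By Lemma 4, $U'<1$ everywhere, and $U'\le\theta$ for $z\le0$. By continuity on $[0,a]$, there is $\gamma>0$ with $U'\le1-\gamma$ for $z\le a$. Hence $-\mathcal K(\eta,1_D)\le\delta-\gamma\alpha$, and Lemma 4 yields
$$\mathcal K(\zeta)\le\tfrac32\tau^2P+2s(\delta-\gamma\alpha).\tag{13}$$

Next,
$$\int_D\nabla z\cdot\nabla\phi=\int(z-a)_+(\zeta-\bar\zeta)=-\beta+\tau(1-\theta)\int_D(z-a)\ge-\beta.$$
The function $\psi_1$ has mean zero and $0\le\psi_1'\le1/n$. So
$$\int_Dz\phi=\int\zeta\psi_1=\int\eta\psi_1+\tau\int_D\psi_1\ge-\frac\delta n\ge-\frac\delta2.$$
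Combining these two bounds with (12) and (13),
$$J=2\int\zeta\,e\cdot V-2\tau\int_De\cdot V\le\tfrac32\tau^2P+(2-\tau)\delta+2\tau\beta+n\int z\phi^2-2s\gamma\alpha.$$
By (7), $\tau\delta\ge\tau^2P$, and (11) follows.

### Step 5. Conclusion

Insert (8) and (11) in (10). By Lemma 1, $\frac12\mu sa\tau^2P\le\tau^2\kappa m$. By Lemma 2 and $\|V\|^2\le(1+\frac1n)\|\nabla\phi\|^2$,
$$-(\mu+\kappa)\|\nabla\phi\|^2+\mu sa\,n\int z\phi^2\le-c\|V\|^2.$$
Therefore
$$Q\le-\tfrac12\tau^2m-2\mu a\gamma s^2\alpha+\int_B\Big(-2s\big(1+q(X,Z)\big)+s^2\mu|Z|^2+2s\mu\,Z\cdot V-c|V|^2\Big).$$
Now use (5), the bound $2s\mu\,Z\cdot V-c|V|^2\le s^2\mu^2|Z|^2/c$, and $s^2\le s$. We get
$$Q\le-\tfrac12\tau^2m-2\mu a\gamma s^2\alpha-s\,c_1\int_B|Z|^2,\tag{14}$$
where $c_1=\mu+\kappa+2-\mu^2/c$ is positive by Lemma 2.

If $s\le1/2$, then (14) gives $Q\le-m/8$. For $s\ge1/2$ we use the other two terms. The distribution of $z$ on $\mathbb S^n$ has density at most $|\mathbb S^{n-1}|$, so
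$$\alpha\ge\frac{|A|^2}{2|\mathbb S^{n-1}|},\qquad\int_B|Z|^2\ge\int_B(z-a)^2\ge\frac{|B|^3}{3|\mathbb S^{n-1}|^2}.$$
In all cases, $Q\le-C'(n,m)\,|\Omega\triangle D|^p$ with $C'>0$, where $p=2$ if $a>0$ and $p=3$ if $a=0$.

If $|\Omega\triangle D|=0$, then $\Omega=D$, since both sets are Lipschitz. Otherwise $Q<0$, so $F\not\equiv0$ on $\Omega$. Since $|\zeta|\le1$, the integral $\int_\Omega|F|^2$ is bounded in terms of $n$ and $m$. Theorem A now follows from (9). ∎

## 5. Proof of Theorem B

We remove $2n$ small spheroids, the configuration used in [BLMN] and [HLWZ]. The new point is the choice of their position, which gives the explicit range. Their effect is computed by a blow-up of the torsional rigidity, as in [FLO].

### Position of the holes

Put $S=\sin R$. Since $a\le-1/n$, (4) gives $\mu<n$. Hence
$$\mu S^2<n(1+a)(1-a)\le(n-1)(1-a).\tag{15}$$
Let $W=g'^2+(n-1)g^2/y^2-\mu g^2$. By (2), $W=gg''$ at critical points of $g$. We claim that some $r_0\in(0,R)$ satisfies
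$$\big(W+2|g'|g/y\big)(r_0)<W(R).\tag{16}$$

If $g''(R)>0$, take an interior maximum point $r_0$ of $g$. There $g'(r_0)=0$ and $W(r_0)\le0<W(R)$.

If $g''(R)\le0$, the left derivative of $W+2|g'|g/y$ at $R$ is
$$-\frac{2(n-1)a}S+2g''(R)=\frac2S\big((n-1)(1-a)-\mu S^2\big).$$
This is positive by (15), so any $r_0$ slightly below $R$ works.

### Shape of the holes

We use the classical uniform-field property of an ellipsoid $\Sigma\subset\mathbb R^n$ (see [M, Ch. 7]). In principal axes, the $L^2(\mathbb R^n)$ projection of $\xi1_\Sigma$ onto gradient fields equals the constant vector $(d_i\xi_i)_i$ inside $\Sigma$. The depolarization factors $d_i$ are positive and sum to $1$. For every $t\in(0,1)$ there is a spheroid with axial factor $1-t$ and all other factors equal to $t/(n-1)$.

Let $\xi'_i=\xi_i/(1-d_i)$, and let $\Phi$ be the projection of $\xi'1_\Sigma$. Then $\Phi-\xi'1_\Sigma$ is orthogonal to gradients and equals $-\xi$ in $\Sigma$. Hence
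$$\int_\Sigma\xi\cdot\nabla h=\int_{\mathbb R^n\setminus\Sigma}\Phi\cdot\nabla h\qquad\text{whenever }\nabla h\in L^2(\mathbb R^n).$$
Applying this also with $\nabla h=\Phi$, we find
$$2\int_\Sigma\xi\cdot\nabla h-\int_{\mathbb R^n\setminus\Sigma}|\nabla h|^2\le\int_{\mathbb R^n\setminus\Sigma}|\Phi|^2=|\Sigma|\sum_i\frac{d_i\xi_i^2}{1-d_i}=:\mathcal T(\xi).\tag{17}$$

The infimum over $t$ of $\frac{1-t}tg'^2+\frac t{1-t}\frac{g^2}{y^2}$ is $2|g'|g/y$. By (16), we can therefore fix $t$, and a corresponding spheroid $\Sigma$ centered at $0$, such that
$$\Gamma:=\Big(W+\frac{1-t}t\,g'^2+\frac t{1-t/(n-1)}\,\frac{g^2}{y^2}\Big)(r_0)<W(R).$$

Let $e_1,\dots,e_n$ be an orthonormal basis of $e^\perp$. At each of the $2n$ points $p=\pm\sin r_0\,e_i+\cos r_0\,e$, place a copy of $\varepsilon\Sigma$ in normal coordinates, with its axis along the meridian. Call the union of these holes $\Sigma_\varepsilon$.

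Let $f=g\,\omega\cdot k$, where $k\in e^\perp$ is a unit vector. The number $N=\int_Df^2$ does not depend on $k$. Since $\sum_p(\omega(p)\cdot k)^2=2$,
$$\sum_p\Big(|\Sigma|\,q(f,f)(p)+\mathcal T(\nabla f(p))\Big)=2|\Sigma|\,\Gamma.\tag{18}$$

### Comparison of eigenvalues

Let $D_\varepsilon$ be the cap centered at $e$ of volume $|D|+|\Sigma_\varepsilon|$, and let $\Omega_\varepsilon=D_\varepsilon\setminus\overline{\Sigma_\varepsilon}$. Then $|\Omega_\varepsilon|=|D|$. Let $\mu_\varepsilon=\mu_1(D_\varepsilon)$, with eigenspace $E_\varepsilon$. Differentiating the radial problem (2) in $R$ gives
$$\frac{d\mu}{dR}=\frac{S^{n-1}W(R)}{\int_0^Rg^2y^{n-1}dr}.$$
Consequently,
$$N(\mu_\varepsilon-\mu)=2|\Sigma|\,W(R)\,\varepsilon^n+o(\varepsilon^n).\tag{19}$$

Let $q_\varepsilon$ be $q$ with $\mu_\varepsilon$ in place of $\mu$, and put $Q_\varepsilon(h)=\int_{\Omega_\varepsilon}q_\varepsilon(h,h)$. There are uniformly bounded extension operators $H^1(\Omega_\varepsilon)\to H^1(\mathbb S^n)$, obtained from [FLO, Lemma 7.2] in charts and reflection across $\partial D_\varepsilon$. We identify functions $h$ with their extensions.

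For small $\varepsilon$, and $h$ orthogonal in $L^2(\Omega_\varepsilon)$ to $1$ and $E_\varepsilon$, we have
$$Q_\varepsilon(h)\ge c_2\|h\|_{H^1(\Omega_\varepsilon)}^2\tag{20}$$
with $c_2>0$ independent of $\varepsilon$. Otherwise, take an $H^1$-normalized sequence with $\limsup Q_\varepsilon\le0$. A weak limit $h_0$ is orthogonal on $D$ to the constants and to the eigenspace of $\mu$, and satisfies $\int_Dq(h_0,h_0)\le0$. So $h_0=0$ on $D$. Rellich's theorem then gives $Q_\varepsilon\to1$, a contradiction.

Suppose now that $\mu_1(\Omega_\varepsilon)\le\mu$ along a sequence $\varepsilon\to0$. Take corresponding eigenfunctions $v_\varepsilon$ with $\int_{\Omega_\varepsilon}v_\varepsilon^2=N$. By (19),
$$\limsup\varepsilon^{-n}Q_\varepsilon(v_\varepsilon)\le-2|\Sigma|\,W(R).\tag{21}$$
Decompose $v_\varepsilon=f_\varepsilon+h_\varepsilon$, where $f_\varepsilon\in E_\varepsilon$ and $h_\varepsilon\perp E_\varepsilon$ in $L^2(\Omega_\varepsilon)$. The symmetry $\omega\mapsto-\omega$ gives $f_\varepsilon\perp1$, hence $h_\varepsilon\perp1$. The equation for $f_\varepsilon$ on $D_\varepsilon$ gives
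$$Q_\varepsilon(v_\varepsilon)=-\int_{\Sigma_\varepsilon}q_\varepsilon(f_\varepsilon,f_\varepsilon)-2\int_{\Sigma_\varepsilon}q_\varepsilon(f_\varepsilon,h_\varepsilon)+Q_\varepsilon(h_\varepsilon).\tag{22}$$
The first term is $O(\varepsilon^n)$ and the second is $O(\varepsilon^{n/2}\|h_\varepsilon\|_{H^1})$. So (20) and (21) imply $\|h_\varepsilon\|_{H^1}=O(\varepsilon^{n/2})$.

Along a subsequence, the following limits exist.

- $f_\varepsilon\to f=g\,\omega\cdot k$ smoothly near the holes, with $|k|=1$.
- $\varepsilon^{-n/2}h_\varepsilon\to h_0$ weakly in $H^1$ and strongly in $L^2$. Here $\int_Dh_0=0$, so $\int_Dq(h_0,h_0)\ge0$.
- For each $p$, the gradients of $\xi\mapsto\varepsilon^{-1}h_\varepsilon(\exp_p\varepsilon\xi)$ converge weakly in $L^2_{\rm loc}$ to some $\nabla h_p\in L^2(\mathbb R^n)$.

The strong $L^2$ convergence gives $\int_{\Sigma_\varepsilon}f_\varepsilon h_\varepsilon=o(\varepsilon^n)$. Hence
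$$\varepsilon^{-n}\int_{\Sigma_\varepsilon}q_\varepsilon(f_\varepsilon,h_\varepsilon)\to\sum_p\int_\Sigma\nabla f(p)\cdot\nabla h_p.$$
Apply weak lower semicontinuity separately within distance $\ell\varepsilon$ of the points $p$, and at distance more than $1/\ell$ from them. Letting $\ell\to\infty$,
$$\liminf\varepsilon^{-n}Q_\varepsilon(h_\varepsilon)\ge\int_Dq(h_0,h_0)+\sum_p\int_{\mathbb R^n\setminus\Sigma}|\nabla h_p|^2.$$
Together with (22), (17) and (18), these limits give
$$\liminf\varepsilon^{-n}Q_\varepsilon(v_\varepsilon)\ge-2|\Sigma|\,\Gamma>-2|\Sigma|\,W(R).$$
This contradicts (21). Hence $\mu_1(\Omega_\varepsilon)>\mu_1(D)$ for all small $\varepsilon$. ∎
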